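\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ent}{\mathbf h}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Invariant measures from homotopy data]{Invariant measures from homotopy data: Weyl chamber flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a cocompact lattice in $SL(n,\R)$, $n\ge3$. We show that a $C^2$ action of $\R^{n-1}$ on a closed manifold whose orbits have the same large scale homotopy behavior as those of the Weyl chamber flow on $\Gamma\backslash SL(n,\R)$ can exist only in dimension at least $n^2-1$. In that dimension it preserves an absolutely continuous measure. No hyperbolicity and no invariant measure are assumed. In particular, the conclusion holds for every smooth action which is merely $C^0$ close to the Weyl chamber flow.

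With respect to this measure the action is, up to finite covers and a linear change of parameter, measurably isomorphic to the Weyl chamber flow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homotopy data and measure rigidity}
For actions of higher rank abelian groups, topological information can force the existence of a geometric structure. This was discovered by Kalinin and Katok \cite{KaK}: a smooth $\Z^k$ action on $\mathbb T^{k+1}$, $k\ge2$, in the homotopy class of a linear Cartan action has an absolutely continuous invariant measure. Katok and Rodriguez Hertz proved that the measure is unique \cite{KRH1}, and extended the existence theorem to infranilmanifolds, provided that the linear model has no multiple or proportional Lyapunov exponents \cite{KRH2}. For actions of maximal rank the homotopy assumption can be replaced by assumptions on a given measure \cite{KKRH,KRH3}.

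The models in all these results are automorphisms of tori and nilmanifolds. The other basic family of higher rank Anosov actions consists of Weyl chamber flows, and the rigidity theorems known for them start from uniform hyperbolicity. Katok and Spatzier \cite{KS} treated $C^1$ small perturbations, and Spatzier and Vinhage \cite{SV} treated actions with a dense set of Anosov elements. To our knowledge there has been no counterpart of \cite{KaK} for this family. The purpose of this paper is to give one for $SL(n,\R)$.

The method of \cite{KaK} meets two obstacles here.
\begin{enumerate}
\item Homotopy data for an $\R^k$ action determine the orbits but not their parametrization. The model is therefore not a factor of the action, and neither its entropy nor the ergodicity of its singular elements can be lifted directly.
\item The roots come in pairs $\pm\chi$. This rules out the argument which gives ergodicity along the walls of Weyl chambers in \cite{KaK}, and also the dichotomy for conditional measures in \cite{KKRH}.
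\end{enumerate}
We deal with the first by counting homotopy classes of orbit segments. This replaces the entropy inequalities for factors in \cite{KRH2,BRHW}. We avoid the second by making no use of recurrence along the walls. The symmetries of a Lyapunov leaf are obtained from commutators instead. That idea is due to Einsiedler and Katok \cite{EK} in the homogeneous case, and its adaptation to the non-uniform setting is mentioned in \cite{KaK} as a direction for further work. In our version the commutator is a closed chain of four affine maps. Its corners need not be typical points, so no product structure of conditional measures is required.

\subsection{Formulation of results}
Throughout, $G=SL(n,\R)$ with $n\ge3$, and $k=n-1$. Let $\fa$ be the space of diagonal matrices of trace zero and $A=\exp\fa$. Let $\Gamma\subset G$ be a cocompact lattice and $\la$ the Haar probability measure on $X=\Gamma\backslash G$. The {\em Weyl chamber flow} is the action $\al_0(s)y=y\exp s$ of $\fa\cong\R^k$ on $X$. The {\em flats} of the symmetric space $S=G/SO(n)$ are the sets $gAo$, where $g\in G$ and $o$ is the base point.

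Let $\al$ be an action of $\R^k$ on a closed connected manifold $M$, and let $\varrho:\pi_1(M)\to\Gamma$ be a homomorphism. The action lifts to the universal cover $\tilde M$. There is a continuous $\varrho$-equivariant map $\varphi:\tilde M\to S$, unique up to bounded distance. We say that {\em the orbits of $\al$ follow flats} if the maps
$$\R^k\to S,\qquad t\mapsto\varphi(\al(t)\tilde x),\qquad \tilde x\in\tilde M,$$
are quasi-isometric embeddings, each with image in a bounded neighborhood of a flat $F(\tilde x)$, and all constants are independent of $\tilde x$. If moreover every flat occurs as some $F(\tilde x)$, we say that $\al$ has {\em Weyl chamber homotopy data}. These conditions involve only the homotopy classes of long orbit segments, up to bounded error.

\begin{theorem}\label{main}
Let $\al$ be a $C^2$ action of $\R^{n-1}$ on a closed manifold $M$ with Weyl chamber homotopy data. Then $\dim M\ge n^2-1$. If $\dim M=n^2-1$, then $\al$ has an ergodic absolutely continuous invariant probability measure.
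\end{theorem}

The next two theorems describe situations where the hypothesis holds for soft reasons.

\begin{theorem}\label{close}
There is $\delta>0$ with the following property. If $\al$ is a $C^2$ action of $\fa$ on $X$ and $\dist(\al(t)x,\al_0(t)x)<\delta$ for all $x\in X$ and $|t|\le1$, then $\al$ has an ergodic absolutely continuous invariant probability measure.
\end{theorem}

\begin{theorem}\label{prime}
Let $n\ge3$ be prime, and let $\Gamma$ be commensurable with the group of elements of norm one in an order of a central division algebra of degree $n$ over $\Q$. If the orbits of $\al$ follow flats and $\varrho(\pi_1(M))$ is not virtually abelian, then $\al$ has Weyl chamber homotopy data. In particular, Theorem~\ref{main} applies when $\al$ is $C^2$.
\end{theorem}

The link between $\al$ and $\al_0$ is as follows. An {\em orbit semiconjugacy} is a continuous map $h:M\to X$ for which there is a continuous $\sigma:\R^k\times M\to\fa$ with $\sigma(0,x)=0$ and
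\begin{equation}\label{semi}
h(\al(t)x)=h(x)\exp\sigma(t,x),\qquad |\sigma(t,x)|\ge c|t|-C,
\end{equation}
where $c,C>0$ are constants. Here $M$ may be disconnected. Since $\al_0$ is locally free, $\sigma$ is a cocycle over $\al$. Hence
\begin{equation}\label{qi}
c|t-t'|-C\le|\sigma(t,x)-\sigma(t',x)|\le C(|t-t'|+1).
\end{equation}
Any continuous map $\varsigma:\R^k\to\R^k$ which satisfies the lower bound in \eqref{qi} is onto. Indeed, on the sphere $|t|=R$ the maps $\varsigma(t)-\varsigma(-rt)$, $0\le r\le1$, have norm at least $cR-C$, and the one with $r=1$ is odd. So $\varsigma(t)-\varsigma(0)$ has odd degree on large spheres. It follows that $h(M)$ is a closed $A$-invariant set.

\begin{lemma}\label{lemma-semi}
If the orbits of $\al$ follow flats, then the lift of $\al$ to a finite cover $M'$ of $M$ has an orbit semiconjugacy $h$. It is onto if and only if every flat occurs.
\end{lemma}

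\begin{proof}
By the observation just made, the nearest point projection of the $\varphi$-image of an orbit to its flat is onto. Two flats at finite Hausdorff distance coincide, so $F(\tilde x)$ is unique. Thus $F$ is equivariant and constant on orbits. It is continuous: if $\tilde x_j\to\tilde x$, then any limit of the flats $F(\tilde x_j)$ contains the image of the orbit of $\tilde x$ in a bounded neighborhood.

Consider the pairs $(\tilde x,g)\in\tilde M\times G$ such that $gAo=F(\tilde x)$ and $go$ is the projection of $\varphi(\tilde x)$ to $F(\tilde x)$. They form a cover of $\tilde M$ whose fiber is the normalizer of $A$ in $SO(n)$, a finite group. Let $M'$ be the quotient of this cover by $\pi_1(M)$, and let $h(\tilde x,g)=\Gamma g$. Along a lifted orbit $g$ moves continuously in a coset of the normalizer of $A$, hence in a coset of $A$. This gives \eqref{semi}. The last assertion follows from the construction.
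\end{proof}

Let $h$ be an orbit semiconjugacy. Fix a continuous compactly supported function $\psi\ge0$ on $\fa$ which is positive on the closed unit ball. For a measure $\mu$ on $M$, define a measure $\mu^\psi$ on $X$ by
$$\int\phi\,d\mu^\psi=\int_M\int_\fa\psi(s)\,\phi(h(x)\exp s)\,ds\,d\mu(x).$$
We call an $\al$-invariant probability measure $\mu$ {\em large} if $\mu^\psi\le C\la$ for some $C$. If $h$ is onto, ergodic large measures exist (Lemma~\ref{exist}). So Theorem~\ref{main} is a consequence of Lemma~\ref{lemma-semi} and the following result, applied on $M'$.

\begin{theorem}\label{tech}
Let $\al$ be a $C^2$ action of $\R^{n-1}$ on a closed manifold $M$ with an orbit semiconjugacy $h$, and let $\mu$ be an ergodic large measure. Then $\dim M\ge n^2-1$. If equality holds, then $\mu$ is absolutely continuous, and after a linear change of parameter its nonzero Lyapunov exponents are the roots of $G$.
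\end{theorem}

In the case of equality the measure can be identified. In particular, the time change $\sigma$ turns out to be measurably trivial. Let $\tilde G$ be the universal (double) cover of $G$.

\begin{theorem}\label{arith}
Under the assumptions of Theorem~\ref{tech}, suppose that $\dim M=n^2-1$. Then there are a lattice $\Gamma'\subset\tilde G$, which projects to a subgroup of finite index in $\Gamma$, and a measurable isomorphism
$$\Psi:(M,\mu)\to(\Gamma'\backslash\tilde G,\ \mathrm{Haar})$$
which conjugates $\al$, after a linear change of parameter, to the Weyl chamber flow. For almost every $x$, the image of $\Psi(x)$ in $X$ lies on the $A$-orbit of $h(x)$.
\end{theorem}

\begin{remark}
The action need not be Anosov, and $h$ need not be injective on the space of orbits. For an example, blow up a compact orbit of $\al_0$. Theorem~\ref{close} fails for $n=2$, since a typical perturbation of a geodesic flow has no absolutely continuous invariant measure. Existence of the measure also fails in dimension above $n^2-1$: take the product of $\al_0$ with an action on a sphere which factors through a north--south flow.
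\end{remark}

We have not settled the following question. We also do not treat other semisimple groups, since Section~\ref{sec-proof} uses the rows and columns of $SL(n,\R)$.

\begin{conjecture}
In the setting of Theorem~\ref{close} the large measure is unique, and one can take $\Gamma'\backslash\tilde G=X$ in Theorem~\ref{arith}.
\end{conjecture}

\section{Lyapunov exponents, Weyl chambers, and unstable manifolds for $\al$}

In this section $\al$ is a $C^2$ action with an orbit semiconjugacy $h$, and the dimension of $M$ is arbitrary. The letter $C$ denotes constants which may change from line to line.

\subsection{Preliminaries}

\subsubsection{Roots}
The roots are the functionals $\chi_{pq}(s)=s_q-s_p$ on $\fa$, $p\ne q$. Conjugation $g\mapsto\exp(-s)g\exp s$ multiplies the entry $g_{pq}$ by $e^{\chi_{pq}(s)}$. For $\chi=\chi_{pq}$ we write $g_\chi=g_{pq}$, and we let $U_\chi$ be the corresponding one-parameter unipotent group. For $t\in\fa$, let $U(t)$ be the group generated by the $U_\chi$ with $\chi(t)>0$, and put
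$$e(t)=\sum_{\chi(t)>0}\chi(t)=e(-t).$$
We specify elements of $\fa$ by their entries, up to adding a scalar matrix.

\subsubsection{Large measures}
On $\hat M=M\times\fa$ consider the two commuting actions
\begin{equation}\label{hat}
\hat\al(t)(x,s)=(\al(t)x,\,s-\sigma(t,x)),\qquad\theta_r(x,s)=(x,s+r),
\end{equation}
and the map $\Phi(x,s)=h(x)\exp s$. Then $\Phi\circ\hat\al(t)=\Phi$ and $\Phi\circ\theta_r=\Phi\cdot\exp r$. By \eqref{qi}, $\hat\al$ is free and proper. If $\mu$ is $\al$-invariant, both actions preserve $\hat\mu=\mu\times ds$.

\begin{lemma}\label{exist}
If $h$ is onto, then there is an ergodic large measure.
\end{lemma}

\begin{proof}
The function $J(x,s)=\int\psi(s-\sigma(t,x))\,dt$ is continuous and $\hat\al$-invariant. It is bounded by \eqref{qi}, and positive because $\sigma(\cdot,x)$ is onto.

Let $m$ be the image of $\la$ under a Borel section of $h$. Let $m_R$ be the average of $\al(t)_*m$ over the ball $B_R\subset\R^k$. Using the bound on $J$ and \eqref{qi}, we get for $\phi\ge0$
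$$\int\phi\,dm_R^\psi\le\frac C{|B_R|}\int_{|s|\le C(R+1)}\int_X\phi(y\exp s)\,d\la(y)\,ds\le C\int\phi\,d\la .$$
So any limit point $\mu$ of $m_R$, as $R\to\infty$, is a large measure.

It remains to pass to an ergodic component. The function $\kappa(x,s)=\psi(s)/J(x,s)$ has integral one over each orbit of $\hat\al$. For an invariant measure $\mu'$, put $\nu_{\mu'}=\Phi_*(\kappa\hat\mu')$. By Fubini's theorem this measure does not change if $\kappa$ is replaced by another function with the same orbit integrals, for instance by $\kappa\circ\theta_r$. Hence $\nu_{\mu'}$ is $A$-invariant. It is also bounded above and below by multiples of $(\mu')^\psi$. Since $\la$ is ergodic for $A$, the measure $\nu_\mu$ is a multiple of $\la$. By ergodicity of $\la$ again, so is $\nu_{\mu'}$ for almost every ergodic component $\mu'$ of $\mu$.
\end{proof}

From now on $\mu$ is an ergodic large measure. The linear map $t\mapsto\int\sigma(t,x)\,d\mu$ is the almost everywhere limit of $\sigma(jt,x)/j$, because that limit is invariant under the whole action. By \eqref{semi} this map is invertible. We use it to identify $\R^k$ with $\fa$. Then for every $t$
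\begin{equation}\label{birk}
\sigma(jt,x)=jt+o(j)\quad\text{as } j\to\pm\infty,\ \text{for $\mu$-almost every } x.
\end{equation}

\subsubsection{Lyapunov exponents}
The Lyapunov exponents of $\mu$ are linear functionals on $\fa$; see \cite[Section 2]{KKRH}. By \eqref{semi} the action is locally free, so the orbit directions contribute $k$ zero exponents.

\subsection{Unstable manifolds and their images}\label{sec-leaves}
We write $W_t(x)$ for the global unstable manifold of $\al(t)$ at $x$. It is defined for almost every $x$, it is an immersed Euclidean space, and it is tangent at $x$ to the sum of the Lyapunov spaces whose exponents are positive at $t$. The family $W_t$ is invariant under the whole action. If every exponent which is positive at $t$ is positive at $t'$, then $W_t(x)\subset W_{t'}(x)$. For these facts see \cite[Section 4]{BRHW}.

We use two results of Ledrappier and Young \cite{LY} for $f=\al(t)$. If $f$ is not ergodic, they are applied to its ergodic components.

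\smallskip
$(\mathcal E)$ {\em There is a measurable partition $\xi$ whose elements are bounded subsets of the leaves of $W_t$, such that $f^{-1}\xi$ refines $\xi$, the partitions $f^{-j}\xi$ separate points, the elements of $f^j\xi$ exhaust the leaves as $j\to\infty$, and $H(f^{-1}\xi\,|\,\xi)=\ent_\mu(f)$.}

\smallskip
$(\mathcal P)$ {\em If $\ent_\mu(f)$ equals the sum of the positive exponents, then the conditional measures $\mu^\xi_x$ are absolutely continuous. The ratio of their densities at $z$ and $x$ is $\prod_{j\ge1}J^u(f^{-j}x)/J^u(f^{-j}z)$, where $J^u$ is the unstable Jacobian.}

\smallskip
For nearby points $x,y\in M$, write $h(y)=h(x)m(x,y)$ with $m(x,y)\in G$ close to the identity, and put
$$u(x,y)=m(x,y)\,\diag(m(x,y))^{-1}.$$
This matrix has ones on the diagonal, and measures the displacement transversal to the $A$-orbits. By \eqref{semi}, as long as the two orbits stay close,
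\begin{equation}\label{scale}
u_\chi(\al(t)x,\al(t)y)=e^{\chi(\sigma(t,x))}\,u_\chi(x,y).
\end{equation}

\begin{lemma}\label{holder}
There is $\beta>0$ such that $|u_\chi(x,y)|\le C\dist(x,y)^\beta$ for all nearby $x,y$ and all roots $\chi$.
\end{lemma}

\begin{proof}
Let $d=\dist(x,y)$ be small. The two orbits stay close, with $|u_\chi|\le1$, for all $|t|\le R=c_1\log(1/d)$. Since $\sigma(\cdot,x)$ is onto and satisfies \eqref{qi}, there is such a $t$ with $\chi(\sigma(t,x))\ge c_2R-C$. Now apply \eqref{scale}.
\end{proof}

For two points $z,z'$ of one leaf $W_t(x)$ we define $m(z,z')$ by lifting $h$ to $G$ along a path in the leaf. Under $\al(-jt)$ the path becomes short, and $m$ is multiplied on both sides by elements of $A$. So $m(z,z')$ has positive diagonal, $u(z,z')$ is defined, and \eqref{scale} remains valid.

\begin{lemma}\label{leaves}
For almost every $x$ and all $z,z'\in W_t(x)$ the following hold.
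\begin{enumerate}
\item If $\limsup\frac1j\log\dist(\al(-jt)z,\al(-jt)z')\le-\omega$, then $u_\chi(z,z')=0$ for every root with $\chi(t)<\beta\omega$.
\item We have $u(z,z')\in U(t)$. Moreover, for $a=\diag(m(x,z))\in A$,
\begin{equation}\label{chain}
u(x,z')=u(x,z)\cdot a\,u(z,z')\,a^{-1}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The point $z$ is backward asymptotic to $x$, so $\sigma(-jt,z)=-jt+o(j)$ by \eqref{birk}. By \eqref{scale} and Lemma~\ref{holder},
$$|u_\chi(z,z')|\le Ce^{j\chi(t)-j\beta\omega+o(j)}.$$
This proves (1). Any two points of the leaf satisfy its hypothesis with some $\omega>0$, so $u(z,z')\in U(t)$. Then \eqref{chain} follows from $m(x,z')=m(x,z)m(z,z')$.
\end{proof}

\subsection{Entropy of homotopy classes}\label{sec-entropy}
Fix $t\ne0$, let $f=\al(t)$, and take $\xi$ as in $(\mathcal E)$. Choose a bounded Borel fundamental domain $D\subset G$ for $\Gamma$, and let $g(x)\in D$ be the lift of $h(x)$. Define $\gamma_j(x)\in\Gamma$ by
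$$g(x)\exp\sigma(jt,x)=\gamma_j(x)\,g(f^jx).$$
The function $\gamma_1$ takes finitely many values, and $\gamma_j=\gamma_1\,(\gamma_1\circ f)\cdots(\gamma_1\circ f^{j-1})$. We also regard $\gamma_j$ as a finite partition of $M$.

\begin{lemma}\label{entropy}
We have $\ent_\mu(f)\ge e(t)$ and $H(\gamma_j\,|\,\xi)\ge j\,e(t)-o(j)$.
\end{lemma}

\begin{proof}
Let $M_j=\{x:|\sigma(jt,x)-jt|\le\ep j\}$. By \eqref{birk}, $\mu(M_j)\to1$.

For a fixed bounded set $D'\subset G$, the Haar measure of $\{g\in D':g\exp s\in\gamma D'\}$ is at most $Ce^{-e(s)}$, uniformly in $\gamma\in\Gamma$ and $s\in\fa$. To see this, cover $D'$ by finitely many small sets. If $g,g'$ lie in one of them and $g\exp s,g'\exp s$ lie in the $\gamma$-translate of another, then $g^{-1}g'$ is close to the identity and $|(g^{-1}g')_\chi|\le Ce^{-\chi(s)}$ for all $\chi$.

Since $\mu$ is large, $\mu(E)\le C\la(h(E)\exp B_1)$ for Borel sets $E$. Covering the ball of radius $\ep j+1$ about $jt$ by polynomially many unit balls, we obtain
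$$\mu\big(M_j\cap\{\gamma_j=\gamma\}\big)\le Ce^{-j(e(t)-C\ep)}\quad\text{for all }\gamma\in\Gamma .$$
As $\ep$ is arbitrary, $H(\gamma_j)\ge je(t)-o(j)$. In particular $\ent_\mu(f)\ge e(t)$.

Since $H(f^{-1}\xi\,|\,\xi)$ is finite, there is a finite partition $Q$, refining $\gamma_1$, with $H(f^{-1}\xi\,|\,\xi\vee Q)<\ep$. Let $Q_j=\bigvee_{i<j}f^{-i}Q$. Then
\begin{equation}\label{Q}
H(f^{-j}\xi\,|\,\xi\vee Q_j)\le j\ep,\qquad H(Q_j)\le j\,\ent_\mu(f)+o(j).
\end{equation}
Also $H(f^{-j}\xi\,|\,\xi)=j\,\ent_\mu(f)$, so $H(Q_j\,|\,\xi)\ge j\,\ent_\mu(f)-j\ep$. Thus the mutual information of $Q_j$ and $\xi$ is at most $j\ep+o(j)$. As $Q_j$ refines $\gamma_j$, we get $H(\gamma_j)-H(\gamma_j\,|\,\xi)\le j\ep+o(j)$. Again $\ep$ is arbitrary.
\end{proof}

\begin{lemma}\label{spread}
For almost every $x$ and every proper closed connected subgroup $V\subset U(t)$ normalized by $\exp\R t$,
$$\mu^\xi_x\{z:u(x,z)\in V\}=0 .$$
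\end{lemma}

\begin{proof}
Let $V$ be such a subgroup, for the moment not necessarily proper. Let $e_V$ be the logarithm of the Jacobian of $v\mapsto\exp(-t)v\exp t$ on $V$. Then $e_V\le e(t)$, with equality only for $V=U(t)$. We claim that
\begin{equation}\label{count}
\#\{\gamma_j(z):z\in\xi(x)\cap M_j,\ u(x,z)\in V\}\le C(x,V)\,e^{j(e_V+C\ep)}.
\end{equation}

The atom $\xi(x)$ is bounded. So $m(x,z)=v\exp b$, with $v$ in a bounded set $V_0\subset V$ and $b$ in a bounded subset of $\fa$. Also $g(x)m(x,z)=\delta g(z)$ with $\delta$ in a finite subset of $\Gamma$. Therefore
$$\delta\gamma_j(z)\,g(f^jz)=g(x)\exp(jt)\cdot\big(\exp(-jt)\,v\exp(jt)\big)\cdot\exp\big(b+\sigma(jt,z)-jt\big).$$
By comparison of volumes in $V$, the set $\exp(-jt)V_0\exp(jt)$ is covered by $Ce^{je_V}$ unit balls of a left invariant metric. The last factor moves a point by at most $C\ep j+C$. So the right hand side lies in a union of $Ce^{j(e_V+C\ep)}$ unit balls of $G$. Each of them meets boundedly many translates of $D$, and \eqref{count} follows.

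Let $\eta(x)=\limsup\frac1jH_{\mu^\xi_x}(\gamma_j)$. For almost every $x$ we have $\mu_x^\xi(M_j)\to1$ for every $\ep$, and $\gamma_j$ takes at most $C^j$ values. So \eqref{count} for $V$ and for $U(t)$ gives
$$\eta(x)\le p\,e_V+(1-p)\,e(t),\qquad p=\mu^\xi_x\{z:u(x,z)\in V\}.$$
In particular $\eta\le e(t)$. By Lemma~\ref{entropy} and Fatou's lemma, $\int\eta\,d\mu\ge e(t)$. Hence $\eta=e(t)$ almost everywhere, and at such points $p=0$ for every proper $V$.
\end{proof}

\subsection{The Weyl chambers persist}

\begin{lemma}\label{chambers}
Every root has a positive multiple among the Lyapunov exponents of $\mu$. Consequently $\dim M\ge n^2-1$. In the case of equality, the exponents transversal to the orbits are simple and have the form $c_\chi\chi$, with one constant $c_\chi>0$ for each root $\chi$.
\end{lemma}

\begin{proof}
Suppose that no exponent is a positive multiple of $\chi$. Choose a point of $\ker\chi$ which lies on no other hyperplane defined by a root or by a nonzero exponent. Take $t,t'$ near it with $\chi(t)>0>\chi(t')$. Every exponent which is positive at $t$ is then positive at $t'$, so $W_t(x)\subset W_{t'}(x)$. By Lemma~\ref{leaves}, $u(x,z)\in U(t)\cap U(t')$ for all $z\in W_t(x)$. This contradicts Lemma~\ref{spread}.

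There are $n^2-n$ roots, no two of them positively proportional, and there are $n-1$ orbit directions. The remaining assertions follow.
\end{proof}

\section{Proof of Theorem~\ref{tech}}\label{sec-proof}

We now assume that $\dim M=n^2-1$, and denote by $E_\chi$ the Lyapunov line with exponent $c_\chi\chi$. The main task is to prove that $c_\chi=1$.

\subsection{Linear structures on rows and columns}
A {\em row} is a set of roots $\{\chi_{pr}:r\ne p\}$, and a {\em column} is a set $\{\chi_{rq}:r\ne q\}$. Let $P$ be a row or a column. It is a basis of $\fa^*$. The element $t_P$ on which all roots of $P$ equal $1$ is positive on no other root. We put
$$W^P=W_{t_P},\qquad U_P=U(t_P),\qquad E^P=\bigoplus_{\chi\in P}E_\chi .$$
The group $U_P$ is a vector group, on which $\exp t_P$ acts by a scalar. Hence Lemma~\ref{spread} applies to every hyperplane in $U_P$.

\begin{lemma}\label{linear}
There is a measurable family of $C^1$ diffeomorphisms $H^P_x:W^P(x)\to E^P(x)$, defined for almost every $x$, such that $H^P_x(x)=0$, $D_xH^P_x=\mathrm{Id}$, and for every $t$
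$$H^P_{\al(t)x}\circ\al(t)=D_x\al(t)\circ H^P_x .$$
\end{lemma}

\begin{proof}
Since $P$ is a basis, there is $t$ with $c_\chi\chi(t)=1$ for all $\chi\in P$. Then $\al(-t)$ contracts the invariant family $W^P$ with a single Lyapunov exponent. The normal form theorem for non-uniform contractions \cite{KaSa} says that in this case the normal form is linear, that the coordinates with the stated normalization are unique, and that they also linearize commuting maps. For one-dimensional leaves this is the construction of \cite[Section 3.1]{KaK}.
\end{proof}

The component of $H^P_x(z)$ in $E_\chi(x)$ will be called the {\em $\chi$-coordinate} of $z$.

By Luzin's theorem there are compact sets $\La_1\subset\La_2\subset\cdots$, with $\mu(\La_i)\to1$, on which the Lyapunov splitting is continuous and the maps $(H^P_x)^{-1}$ depend continuously on $x$ in the $C^1$ topology on compact sets. The arguments below involve finitely many elements $t$. We call a point {\em typical} if the almost everywhere statements made so far hold along its orbit under each of these $\al(t)$, and if its backward orbit visits $\La_i$ with a frequency which tends to $1$ as $i\to\infty$. Almost every point is typical.

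Let $x$ be typical, let $z\ne z'$ be any points of $W^P(x)$, and let all roots of $P$ be positive at $t$. Then
\begin{equation}\label{rate}
\lim_{j\to\infty}\tfrac1j\log\dist(\al(-jt)z,\al(-jt)z')=-\min c_\chi\chi(t),
\end{equation}
where the minimum is over those $\chi\in P$ for which the $\chi$-coordinates of $z$ and $z'$ differ. Indeed, at the late times when $\al(-jt)x\in\La_i$, the distance is comparable to $\|D_x\al(-jt)(H_x^Pz-H_x^Pz')\|$. The gaps between these times are $o(j)$.

\begin{lemma}\label{product}
If $x$ is typical and $z,z'\in W^P(x)$ have the same $\chi$-coordinate, then $u(z,z')\in U_P$ and $u_\chi(z,z')=0$.
\end{lemma}

\begin{proof}
The first assertion is part of Lemma~\ref{leaves}. For the second, choose $t$ so that the roots of $P$ other than $\chi$ equal $1$ at $t$, and $0<\chi(t)<\beta\min_{\chi'} c_{\chi'}$. Then $W^P(x)\subset W_t(x)$, and we apply \eqref{rate} and Lemma~\ref{leaves}(1).
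\end{proof}

\subsection{Intersections of row and column leaves}
Fix a root $\chi=\chi_{pq}$. Let $R$ be its row and $K$ its column. The roots which are positive at $t_N=t_R+t_K$ are exactly those of $R\cup K$. Put $W^N=W_{t_N}$ and $U_N=U(t_N)$. Inside $W^N(x)$ the leaves $W^R(x)$ and $W^K(x)$ meet transversally at $x$, along a curve tangent to $E_\chi(x)$.

The next lemma is the place where non-typical points are handled.

\begin{lemma}\label{hinge}
Let $x_1,x_2$ be typical points, and let $\ell$ be a compact $C^1$ arc contained in $W^R(x_1)\cap W^K(x_2)$. In each of the two leaves only the $\chi$-coordinate varies along $\ell$. The two resulting parameters on $\ell$ differ by an affine map.
\end{lemma}

\begin{proof}
Let $r\ne p,q$. Take $t$ with entries $t_p=0$, $t_r=\ep$, $t_q=2$, and all other entries equal to $1$. All roots of $R\cup K$ are positive at $t$, those of $K$ are at least $1$, and $\chi_{pr}(t)=\ep$. By \eqref{rate} for $W^K(x_2)$, points of $\ell$ approach each other under $\al(-t)$ at a rate bounded below independently of $\ep$. If $\ep$ is small, \eqref{rate} for $W^R(x_1)$ shows that they have the same $\chi_{pr}$-coordinate. The same argument with $t_r=2-\ep$ applies to the other leaf.

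Let $\pi_1,\pi_2$ be the two $\chi$-coordinates on $\ell$, measured by length in the lines $E_\chi$. The map $\al(-jt_N)$ multiplies each of them by a constant. So it does not change the ratio of the values of $|d\pi_1/d\pi_2|$ at two given points of $\ell$. For large $i$ there are infinitely many $j$ with both $\al(-jt_N)x_1$ and $\al(-jt_N)x_2$ in $\La_i$. Along these times the image of $\ell$ shrinks towards both base points. Since $D_xH^P_x=\mathrm{Id}$, the derivative of either coordinate with respect to arc length on this image tends uniformly to $1$ in absolute value. Hence the ratio equals $1$.
\end{proof}

\subsection{Commutators}
For $v\in E_\chi(x)$ define
$$F_x(v)=u_\chi\big(x,(H^R_x)^{-1}v\big).$$
This function is continuous and $F_x(0)=0$. By \eqref{scale},
\begin{equation}\label{equiv}
F_{\al(t)x}(D_x\al(t)v)=e^{\chi(\sigma(t,x))}F_x(v).
\end{equation}

\begin{lemma}\label{commutator}
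For almost every $x$ there are an open interval $I\ni0$ in $E_\chi(x)$, affine maps $g_m$ of $E_\chi(x)$ converging to the identity, and numbers $\tau_m\ne0$ such that
$$F_x\circ g_m=F_x+\tau_m\quad\text{on } I.$$
\end{lemma}

\begin{proof}
Write an element of $U_N$ as $(a,b,c)$. Here $a$ and $b$ are the vectors of entries in positions $(p,r)$ and $(r,q)$, $r\ne p,q$, and $c$ is the entry $(p,q)$. The product is
\begin{equation}\label{heis}
(a,b,c)(a',b',c')=(a+a',\ b+b',\ c+c'+\langle a,b'\rangle).
\end{equation}
The subgroups $U_R$ and $U_K$ are given by $b=0$ and $a=0$. For $z\in W^N(x)$ put $u(x,z)=(a(z),b(z),c(z))$.

Conjugation by $A$ only rescales entries. So \eqref{chain}, \eqref{heis} and Lemma~\ref{product} give two rules, valid for all points on the row leaf or column leaf of any typical point of $W^N(x)$.
\begin{itemize}
\item On a row leaf $b$ is constant. If $z,z'$ on it have the same $\chi$-coordinate, then $c(z')=c(z)$.
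\item On a column leaf $a$ is constant. If $z,z'$ on it have the same $\chi$-coordinate, then $c(z')=c(z)+\langle a(z),b(z')-b(z)\rangle$.
\end{itemize}

Almost every $x$ lies in some $\La_i$ and, for both $W^R$ and $W^K$, belongs to the support in the leaf of the conditional measure restricted to $\La_i$. By Lemma~\ref{spread} we can therefore choose a typical point $y\in\La_i\cap W^R(x)$, arbitrarily close to $x$ in the leaf, with $a(y)\ne0$. By the same lemma we can then choose a typical point $x'\in\La_i\cap W^K(x)$, arbitrarily close to $x$ in the leaf, with
$$\tau=\langle a(y),b(x')\rangle\ne0 .$$

As $y,x'\to x$, discs of a fixed size in $W^K(y)$ and $W^R(x')$ converge in the $C^1$ topology, inside $W^N(x)$, to the corresponding discs through $x$. By transversality we obtain four arcs:
$$
\begin{array}{ll}
\ell_0\subset W^R(x)\cap W^K(x), & (a,b)=(0,0),\\
\ell_1\subset W^R(x)\cap W^K(y), & (a,b)=(a(y),0),\\
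\ell_2\subset W^R(x')\cap W^K(y), & (a,b)=(a(y),b(x')),\\
\ell_3\subset W^R(x')\cap W^K(x), & (a,b)=(0,b(x')).
\end{array}
$$
All of them converge to $\ell_0$, which is a fixed arc through $x$. The values of $(a,b)$ come from the two rules.

Consecutive arcs lie in a common leaf. We map each arc to the next by keeping the $\chi$-coordinate of that leaf fixed:
$$\ell_0\xrightarrow{\ W^R(x)\ }\ell_1\xrightarrow{\ W^K(y)\ }\ell_2\xrightarrow{\ W^R(x')\ }\ell_3\xrightarrow{\ W^K(x)\ }\ell_0 .$$
By continuity on $\La_i$, the composition $g$ is defined on a fixed neighborhood of $x$ in $\ell_0$ and tends to the identity as $y,x'\to x$. By Lemma~\ref{hinge}, $H^R_x$ identifies $\ell_0$ with an interval of $E_\chi(x)$, and $g$ is affine in this parameter.

By the two rules, the first, third and fourth maps preserve $c$, and the second adds $\tau$ to it. Since $c=F_x$ on $\ell_0$, we have $F_x\circ g=F_x+\tau$.
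\end{proof}

\begin{lemma}\label{affine}
For almost every $x$ the function $F_x$ is linear and nonzero. Moreover, $c_\chi=1$.
\end{lemma}

\begin{proof}
For large $m$, the map $g_m$ is the time-one map of an affine vector field $Y_m\to0$. It has no fixed point in $I$, because $\tau_m\ne0$. Let $\ep_m>0$ be the norm of $Y_m$. After passing to a subsequence, $Y_m/\ep_m$ converges to a nonzero affine field $Y$. A zero of $Y$ in $I$ would be simple and would persist for $Y_m$, so $Y(0)\ne0$.

For small $|r|$ and $j_m=\lfloor r/\ep_m\rfloor$, the first $j_m$ iterates of $0$ under $g_m$ stay in $I$, and $g_m^{j_m}(0)\to\exp(rY)(0)$. Thus $F_x(\exp(rY)(0))=\lim j_m\tau_m$. It follows that $\tau_m/\ep_m$ has a finite limit $\tau_*$ and that
$$F_x(\exp(rY)(0))=\tau_*r .$$
If $\tau_*=0$, then $F_x$ vanishes near $0$, which contradicts $F_x(g_m(0))=\tau_m\ne0$. Hence $F_x$ has a nonzero derivative $d_x\in E_\chi(x)^*$ at $0$.

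Differentiating \eqref{equiv} gives
$$d_{\al(t)x}\circ D_x\al(t)|_{E_\chi}=e^{\chi(\sigma(t,x))}d_x .$$
The function $x\mapsto\|d_x\|$ is measurable and positive. By recurrence and \eqref{birk}, the exponent of $E_\chi$ equals $\chi$.

Finally, the quotient $F_x(v)/d_x(v)$ is invariant under $D\al$. It tends to $1$ as $v\to0$, uniformly in $x$ on sets of measure arbitrarily close to $1$. Contracting $v$ along a sequence of returns to such a set shows that the quotient equals $1$.
\end{proof}

\subsection{Conclusion of the proof}\label{sec-concl}
The root $\chi$ was arbitrary, so the nonzero exponents of $\mu$ are the roots. By Lemma~\ref{entropy} and Ruelle's inequality,
\begin{equation}\label{pesin}
\ent_\mu(\al(t))=e(t)=e(-t)\quad\text{for all } t .
\end{equation}
Take $t$ outside the root hyperplanes. The entropy of $\al(t)$ equals both the sum of its positive exponents and the absolute value of the sum of its negative ones. Its zero exponents correspond to the smooth foliation by orbits, on which the conditional measures are Lebesgue. A diffeomorphism with these properties has an absolutely continuous $\mu$, by the theorem of Ledrappier \cite{L} in the form stated in \cite[Theorem 3.1]{KKRH}. Together with Lemma~\ref{chambers}, this proves Theorem~\ref{tech}. \qed

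\section{Proof of Theorem~\ref{arith}}

We construct an action of $\tilde G$ on the space $(\hat M,\hat\mu)$ of \eqref{hat}. The use of Steinberg relations follows Damjanovi\'c and Katok \cite{DK}. The passage from leafwise translations to a homogeneous structure is in the spirit of \cite{KRH3,BL}.

\subsection{Injectivity along unstable manifolds}

\begin{lemma}\label{inj}
For every $t\neq 0$ there is a set $\Omega$ of full measure such that, if $z,z'\in\Omega$ lie on one leaf of $W_t$ and $u(z,z')$ is the identity, then $z=z'$.
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec-entropy}. Let $\xi'(x)$ be the set of $z\in\xi(x)$ for which $u(x,z)$ is the identity. This is a measurable partition, and $f^{-j}\xi'=f^{-j}\xi\vee\xi'$. By \eqref{count} with $V$ trivial, $H(\gamma_j\,|\,\xi')=o(j)$. Hence
\begin{align*}
jH(f^{-1}\xi'\,|\,\xi')=H(f^{-j}\xi\,|\,\xi')
&\le H(f^{-j}\xi\,|\,\xi\vee\gamma_j)+o(j)\\
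&=H(f^{-j}\xi\vee\gamma_j\,|\,\xi)-H(\gamma_j\,|\,\xi)+o(j).
\end{align*}
By \eqref{Q}, the first term in the last line is at most $j\,\ent_\mu(f)+j\ep+o(j)$. By Lemma~\ref{entropy} and \eqref{pesin}, the second is at least $j\,\ent_\mu(f)-o(j)$. So $H(f^{-1}\xi'\,|\,\xi')=0$.

Thus $\xi'$ refines every $f^{-j}\xi$, and it is the partition into points. The same then holds for $f^j\xi'$, and the elements of $f^j\xi$ exhaust the leaves.
\end{proof}

\subsection{The action of $\tilde G$}
On $W_t(x)\times\fa$ the map $\Phi$ has the lift
$$\tilde\Phi(z,s)=g(x)\,m(x,z)\exp s\ \in\ g(x)\,U(t)A .$$
Let $R$ be a row. By Lemmas~\ref{product} and \ref{affine}, the map $u(x,\cdot):W^R(x)\to U_R$ is a linear isomorphism in the coordinates $H^R_x$. So $\tilde\Phi$ identifies $W^R(x)\times\fa$ with $g(x)U_RA$. Pulling back right multiplication, we obtain an action of $U_R$ on $\hat M$.

This action preserves $\hat\mu$. Indeed, by \eqref{pesin} statement $(\mathcal P)$ applies to $t_R$, and the infinite product in it is the Jacobian of $H^R_x$. So in the coordinates $g(x)v\exp s$ the conditional measure of $\hat\mu$ is $dv\,ds$, which is invariant under right multiplication by $U_R$.

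Each root lies in one row, so we now have a measure preserving flow for each group $U_\chi$. These flows commute with $\hat\al$ and are mapped by $\Phi$ to the root flows on $X$. The action $\theta_s$ normalizes them in the same way as $\exp s$ normalizes $U_\chi$.

The flows satisfy the Steinberg relations. Each such relation involves only roots which are positive at a common $t$. Applied to almost any point, its two sides give points of one set $W_t(x)\times\fa$ which lie over $\Omega$ and have the same image under $\tilde\Phi$. By Lemma~\ref{inj} these points coincide. So the Steinberg group $St_n(\R)$ acts on $(\hat M,\hat\mu)$.

We use the following facts from \cite[Sections 9, 10 and Appendix]{M}. The kernel of $St_n(\R)\to G$ is central and is generated by the symbols $\{a,b\}$. A continuous symbol on $\R$ with values in a Hausdorff group is trivial whenever $a>0$ or $b>0$. The quotient of $St_n(\R)$ by the symbols of this kind is $\tilde G$. Now a symbol is a fixed word in root elements whose parameters depend continuously on $a,b$. Its image in the Polish group of automorphisms of $(\hat M,\hat\mu)$ is therefore continuous, and the action factors through $\tilde G$. By the Bruhat decomposition the resulting homomorphism is Borel, hence continuous.

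Let $a_s\in\tilde G$ be the lift of $\exp s$ which depends continuously on $s$ and is the identity at $s=0$. Put $\zeta_s=\theta_sa_s^{-1}$. Then $\zeta$ is an action of $\fa$ which commutes with $\tilde G$ and with $\hat\al$, and $\Phi\circ\zeta_s=\Phi$. Altogether the group
$$\mathbf G=\tilde G\times\fa\times\R^k$$
acts on $(\hat M,\hat\mu)$. The action is ergodic because it contains $\theta$ and $\hat\al$. We take a point realization of it \cite[Appendix B]{Z}.

\subsection{Conclusion of the proof}
Fix $t$ outside the root hyperplanes. On $W_t(x)\times\fa$ the map $\tilde\Phi$ is injective on a set of full conditional measure, by Lemma~\ref{inj}. It carries the action generated by $U(t)$ and $\theta$ to the transitive action of $U(t)A$ on itself. So almost every pair of points of $W_t(x)\times\fa$ lies on one orbit of this action. The same holds for $-t$.

Since $\mu$ is absolutely continuous, and so are the stable and unstable laminations, Hopf's argument applies in a Pesin set. For a set of pairs $(x,x')$ of positive measure, $W_t(x)$ meets the $\al$-orbit of $W_{-t}(x')$ at a point which forms such generic pairs along both leaves. Consequently there is a point of $\hat M$ whose image under the subset
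$$\mathcal S=U(t)\cdot U(-t)\cdot\theta(\fa)\cdot\hat\al(\R^k)\subset\mathbf G$$
has positive measure. By ergodicity, $\hat M$ is a homogeneous space of $\mathbf G$, up to a null set. Its dimension as a homogeneous space is at most $\dim\mathcal S=\dim G+k$.

The map $\Phi$ agrees almost everywhere with a smooth equivariant map from this homogeneous space onto $X$. Its fibers have dimension at most $k$, and $\hat\al$ acts freely along them. So the components of the fibers are the orbits of $\hat\al$. As $\zeta$ preserves the fibers and is central, $\zeta_s=\hat\al(Ls)$ for a linear map $L$.

Thus $\tilde G\times\R^k$ acts transitively. The stabilizer of a point over the identity coset is the graph of a homomorphism $\Gamma'\to\R^k$, where $\Gamma'\subset\tilde G$ projects into $\Gamma$. The quotient of $(\hat M,\hat\mu)$ by $\hat\al$ has the finite measure $\int\kappa\,d\hat\mu$, with $\kappa$ as in Lemma~\ref{exist}. So $\Gamma'$ is a lattice. By Kazhdan's property (T) it has finite abelianization \cite[Chapter 7]{Z}, and the homomorphism is trivial. Therefore
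$$\hat M\cong(\Gamma'\backslash\tilde G)\times\R^k,\qquad\hat\al(t)(y,r)=(y,r+t),\qquad\theta_s(y,r)=(ya_s,r+Ls).$$

For $s\ne0$ the map $\theta_s$ has no recurrence, while $a_s$ preserves a finite measure on $\Gamma'\backslash\tilde G$. So $Ls\ne0$, and $L$ is invertible. Each orbit of $\theta$ then meets the set $r=0$ exactly once. Since $M$ is the space of orbits of $\theta$, this defines an isomorphism $\Psi$ from $(M,\mu)$ to $\Gamma'\backslash\tilde G$ with Haar measure. It conjugates $\al(t)$ to right multiplication by $a_{-L^{-1}t}$. The image of $\Psi(x)$ in $X$ is $\Phi(x,s)=h(x)\exp s$ for some $s$. \qed

\section{Proof of Theorems~\ref{close} and \ref{prime}}

\subsection{Perturbations which are small in the uniform topology}
Lift $\al$ to $G$, and write the lift as $g\mapsto gB(t,x)$, where $x=\Gamma g$. Then $B$ is continuous and
$$B(t+t',x)=B(t,x)B(t',\al(t)x).$$
If $\delta$ is small, $B(t,x)$ is uniformly close to $\exp t$ for $|t|\le1$.

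Fix a unit vector $t_0$ with distinct entries. By the cone criterion, the linear cocycle $B(t_0,x)^{-1}$ over $\al(t_0)$ has a dominated splitting into $n$ continuous line fields close to the coordinate axes. Such a splitting is unique, so it is invariant under all the commuting maps $B(t,x)^{-1}$. Choose a continuous map $T:X\to G$, close to the identity, whose columns span these lines. Then
$$T(x)^{-1}B(t,x)\,T(\al(t)x)=\exp\sigma(t,x)$$
for a continuous cocycle $\sigma$ with values in $\fa$. For small $\delta$ we have $|\sigma(t,x)-t|\le\frac14$ when $|t|\le1$, and hence $|\sigma(t,x)-t|\le\frac14(|t|+1)$ for all $t$.

The map $h(x)=xT(x)$ thus satisfies \eqref{semi}. It is homotopic to the identity, so it is onto. Theorem~\ref{close} follows from Lemma~\ref{exist} and Theorem~\ref{tech}. \qed

\subsection{Lattices from division algebras}
Let $h$ be given by Lemma~\ref{lemma-semi}, and let $Z=h(M')$. This set is closed and $A$-invariant, and we must show that $Z=X$. We first find a unipotent orbit in $Z$, by a rescaling argument of the kind used in \cite{LW}.

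Call a compact connected set $E$ of small matrices with zero diagonal {\em admissible} if $0\in E$, $E\ne\{0\}$, and there is $y\in Z$ such that $y[I+w]\in Z$ for all $w\in E$. Here the bracket denotes rescaling to determinant one.

The map $F$ is not constant. Otherwise $\varrho(\pi_1(M))$ would lie in the stabilizer of a flat, which is virtually abelian. Hence there is a short path $x_r$ in $M'$ along which $u(x_0,x_r)$ is not constant, and the matrices $u(x_0,x_r)-I$ form an admissible set.

Choose an admissible set $E$ for which the set $\Sigma$ of roots whose entries do not vanish identically on $E$ is minimal. Suppose that $\Sigma$ contains two roots $\chi,\chi'$, and take $t$ with $\chi(t)>0>\chi'(t)$. Intersect $\exp(-jt)E\exp(jt)$ with a small closed ball, and let $E_j$ be the component of $0$. For large $j$ it reaches the boundary of the ball, and it is admissible with base point $y\exp(jt)$. A Hausdorff limit of the sets $E_j$ is admissible. Its entries vanish at $\chi'$ and outside $\Sigma$, which contradicts minimality.

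So $\Sigma=\{\chi\}$, and $Z$ contains an interval of a $U_\chi$-orbit. Expanding this interval about its midpoint by elements of $A$ and passing to a limit, we find a whole $U_\chi$-orbit in $Z$.

By Ratner's theorem \cite{R}, the closure of this orbit is a closed orbit of finite volume of a connected group containing $U_\chi$. After conjugation this group $H$ meets $\Gamma$ in a lattice. The Zariski closure of $H\cap\Gamma$ is defined over $\Q$, and by Borel's density theorem it contains a unipotent one-parameter subgroup. In the norm one group of a division algebra of prime degree, every proper connected $\Q$-subgroup is a torus \cite{GG}. So $H\cap\Gamma$ is Zariski dense. It normalizes the Lie algebra of $H$, and therefore $H=G$. Hence $Z=X$, and by Lemma~\ref{lemma-semi} every flat occurs. \qed

\begin{thebibliography}{KKRH}

\bibitem[BL]{BL} A. Brown, H. Lee, {\em Positive entropy actions by higher-rank lattices}, arXiv:2409.05991.

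\bibitem[BRHW]{BRHW} A. Brown, F. Rodriguez Hertz, Z. Wang, {\em Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. {\bf 19} (2023); arXiv:1610.09997.

\bibitem[DK]{DK} D. Damjanovi\'c, A. Katok, {\em Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\R^k$ actions}, Discrete Contin. Dyn. Syst. {\bf 13} (2005), 985--1005.

\bibitem[EK]{EK} M. Einsiedler, A. Katok, {\em Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. {\bf 56} (2003), 1184--1221.

\bibitem[GG]{GG} S. Garibaldi, P. Gille, {\em Algebraic groups with few subgroups}, J. London Math. Soc. {\bf 80} (2009), 405--430.

\bibitem[KaK]{KaK} B. Kalinin, A. Katok, {\em Measure rigidity beyond uniform hyperbolicity: invariant measures for Cartan actions on tori}, J. Mod. Dyn. {\bf 1} (2007), 123--146.

\bibitem[KKRH]{KKRH} B. Kalinin, A. Katok, F. Rodriguez Hertz, {\em Nonuniform measure rigidity}, Ann. of Math. {\bf 174} (2011), 361--400.

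\bibitem[KaSa]{KaSa} B. Kalinin, V. Sadovskaya, {\em Normal forms for non-uniform contractions}, J. Mod. Dyn. {\bf 11} (2017), 341--368.

\bibitem[KRH1]{KRH1} A. Katok, F. Rodriguez Hertz, {\em Uniqueness of large invariant measures for $\Z^k$ actions with Cartan homotopy data}, J. Mod. Dyn. {\bf 1} (2007), 287--300.

\bibitem[KRH2]{KRH2} A. Katok, F. Rodriguez Hertz, {\em Measure and cocycle rigidity for certain nonuniformly hyperbolic actions of higher-rank abelian groups}, J. Mod. Dyn. {\bf 4} (2010), 487--515.

\bibitem[KRH3]{KRH3} A. Katok, F. Rodriguez Hertz, {\em Arithmeticity and topology of smooth actions of higher rank abelian groups}, J. Mod. Dyn. {\bf 10} (2016), 135--172.

\bibitem[KS]{KS} A. Katok, R. Spatzier, {\em Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. {\bf 216} (1997), 287--314.

\bibitem[L]{L} F. Ledrappier, {\em Propri\'et\'es ergodiques des mesures de Sina\"\i}, Publ. Math. IH\'ES {\bf 59} (1984), 163--188.

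\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, {\em The metric entropy of diffeomorphisms I, II}, Ann. of Math. {\bf 122} (1985), 509--574.

\bibitem[LW]{LW} E. Lindenstrauss, B. Weiss, {\em On sets invariant under the action of the diagonal group}, Ergodic Theory Dynam. Systems {\bf 21} (2001), 1481--1500.

\bibitem[M]{M} J. Milnor, {\em Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton, 1971.

\bibitem[R]{R} M. Ratner, {\em Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. {\bf 63} (1991), 235--280.

\bibitem[SV]{SV} R. Spatzier, K. Vinhage, {\em Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. {\bf 37} (2024), 731--859.

\bibitem[Z]{Z} R. Zimmer, {\em Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
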